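# New rank 2 bundles on $\mathbb P^4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct indecomposable rank 2 vector bundles $F_{a,b}$ on complex $\mathbb P^4$, one for each pair of positive integers $a\le b$. None of them comes from the Horrocks–Mumford bundle by twisting and pulling back, and no finite list of bundles produces them all in this way. Infinitely many are stable. Infinitely many others are unstable, so the Grauert–Schneider conjecture is false on $\mathbb P^4$. Each bundle is the cohomology of a monad built from a Hankel matrix and a $2\times2$ matrix with the same determinant.

## 1. Introduction

Since 1972, every known indecomposable rank 2 vector bundle on complex $\mathbb P^4$ has been a twist of a finite pullback of the Horrocks–Mumford bundle $F_{HM}$ [HM]. See [Bo] for this state of affairs in 2006, and [AHW] for 2026. The bundle $F_{HM}$ is stable with $c_1=-1$ and $c_2=4$, and Decker and Schreyer [DS] proved that these properties determine it up to an automorphism of $\mathbb P^4$. Its restrictions to lines and planes are described in [BHM] and [Bo].

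Two questions have remained open (see [Ha79], [OSS]). The first is whether there is any other example. The second is whether an unstable rank 2 bundle on $\mathbb P^4$ must split. Grauert and Schneider [GS] asserted that it must, but their proof has a gap, and the statement has survived as a conjecture.

In positive characteristic, further bundles were found by Tango [Ta], by Kumar [Ku], and by Kumar, Peterson and Rao [KPR]. Their constructions depend on the Frobenius map. In characteristic zero, $F_{HM}$ has been generalized to classes of reflexive sheaves ([AST], [AHW]), but these have not yielded a new bundle on $\mathbb P^4$.

Here we answer both questions.

**Main Theorem.** *Let $a\le b$ be positive integers and put $k=a+b$. There is an indecomposable rank 2 vector bundle $F_{a,b}$ on complex $\mathbb P^4$ with*
$$c_1=k^2,\qquad c_2=9abk^2 .$$
*These bundles have the following properties.*

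1. *$F_{a,b}$ is stable if $b<5a$. In particular, $F_{1,1}(-2)$ is a stable bundle with $c_1=0$ and $c_2=32$.*
2. *$F_{a,b}$ is unstable if $b>17a$, and it satisfies $c_1^2>4c_2$ if $b\ge 34a$. The bundle $F_{1,34}$ has the Chern classes of $\mathcal O(595)\oplus\mathcal O(630)$.*
3. *No $F_{a,b}$ has the Chern classes of a twist of a finite pullback of $F_{HM}$.*
4. *No finite set of bundles on $\mathbb P^4$ yields all the stable $F_{a,b}$ by twists, finite pullbacks and deformations.*

The construction has two steps. In Section 2 we attach a rank 2 bundle to a Hankel matrix $Y$ and a $2\times2$ matrix $g$ with $\det Y=\det g$. For $Y$ of size 2, this is the monad of the Cayley bundle on the five-dimensional quadric [Ot]. In Section 3 we find a suitable $g$ whenever $Y$ depends on three variables, has corank at most one, and has a perfect power as its determinant.

Using a perfect power to solve such an equation is in the spirit of [Ta] and [KPR], where Frobenius supplies the power. The new point is that a larger Hankel matrix can supply it in characteristic zero. In Section 4, a matrix of size 3 gives the bundles $F_{a,b}$, and a matrix of size 4 gives back $F_{HM}$.

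We obtain no bundles on $\mathbb P^N$ for $N\ge5$, so Hartshorne's splitting conjecture in higher dimension [Ha74] is not affected.

*Notation.* We work over $\mathbb C$, with coordinates $X_0,\dots,X_4$ on $\mathbb P^4$, and we regard Chern classes as integers. For a rank 2 bundle $F$ we put $\Delta(F)=4c_2-c_1^2$. As in [OSS], $F$ is *stable* if $H^0(F(-j))=0$ for all $j\ge c_1/2$. We call it *unstable* if it is not semistable, that is, if $H^0(F(-j))\ne0$ for some $j>c_1/2$.

## 2. Hankel monads

Fix positive integers $n\ge2$, $d$, $e_1$, $e_2$ with $e_1+e_2=nd$. Consider matrices
$$Y=(y_{i+j})_{0\le i,j\le n-1},\qquad g=\begin{pmatrix}g_{11}&g_{12}\\ g_{21}&g_{22}\end{pmatrix}$$
of forms on $\mathbb P^4$, with $\deg y_i=d$ and $\deg g_{ij}=e_j$.

**Definition 2.1.** We call $(Y,g)$ a *Hankel pair* if:

- (H1) $\det Y=\det g$, and this form is not zero;
- (H2) the closed sets $\Sigma=\{\operatorname{rk}Y\le n-2\}$ and $\Gamma=\{g=0\}$ are disjoint and have dimension at most 1.

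Let $(Y,g)$ be a Hankel pair. Write $Y'$ for the adjugate of $Y$ and $I$ for the identity matrix of size $n$, and put
$$\Omega=\begin{pmatrix}0&Y&g_{11}I&g_{12}I\\ -Y&0&g_{21}I&g_{22}I\\ -g_{11}I&-g_{21}I&0&Y'\\ -g_{12}I&-g_{22}I&-Y'&0\end{pmatrix}.$$
This is an instance of the usual tensor product of matrix factorizations (cf. [Kn]). Since $Y$ and $Y'$ are symmetric, $\Omega$ is skew-symmetric. It defines a map
$$\Omega\colon V\to V^*(d),\qquad V=\mathcal O^n\oplus\mathcal O^n\oplus\mathcal O(d-e_1)^n\oplus\mathcal O(d-e_2)^n .$$

**Proposition 2.2.** *The matrix $\Omega$ has rank $2n$ at every point of $\mathbb P^4$.*

*Proof.* With $J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$ we have
$$\Omega=\begin{pmatrix}J\otimes Y&g\otimes I\\ -g^t\otimes I&J\otimes Y'\end{pmatrix}.$$
Where $Y$ is invertible, the Schur complement of the upper left block is
$$J\otimes Y'+(g^tJ^{-1}g)\otimes Y^{-1}=(\det Y-\det g)\,J\otimes Y^{-1}=0 .$$
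So the rank is $2n$ on a dense open set, and at most $2n$ everywhere.

At a point where some $g_{ij}\ne0$, the principal submatrix on the blocks $i$ and $j+2$ is $g_{ij}\,J\otimes I$. It is invertible of size $2n$.

At a point where $g=0$, the matrix $Y$ is singular by (H1), so it has rank exactly $n-1$ by (H2). Then $Y'$ has rank 1, and $\Omega$ has rank $2(n-1)+2=2n$. ∎

Hence $W=\operatorname{Im}\Omega$ is a subbundle of $V^*(d)$ of rank $2n$, and $\Omega$ induces an isomorphism $W\cong W^*(d)$.

Define $S,T\colon\mathbb C^{n-1}\to\mathbb C^n$ by $Sp=(p,0)$ and $Tp=(0,p)$. If $p\neq0$, the vectors $Sp$ and $Tp$ are linearly independent, because their first nonzero entries lie in different positions. Let
$$\iota\colon\mathcal O^{n-1}\to V,\qquad \iota(p)=(Sp,\,Tp,\,0,\,0),$$
and put $\alpha=\Omega\iota$ and $\beta=\iota^t|_W$.

**Theorem 2.3.** *The sequence*
$$0\to\mathcal O^{n-1}\xrightarrow{\ \alpha\ }W\xrightarrow{\ \beta\ }\mathcal O(d)^{n-1}\to0\tag{2.1}$$
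*is a monad. Its cohomology $F=F(Y,g)$ is a rank 2 vector bundle on $\mathbb P^4$ with*
$$c_1(F)=d,\qquad c_2(F)=e_1e_2 .$$

*Proof.* The matrix $S^tYT=(y_{i+j+1})$ is symmetric. Therefore $\beta\alpha=S^tYT-T^tYS=0$.

Next we show that $\alpha$ is injective on every fibre. We have
$$\alpha(p)=\bigl(YTp,\ -YSp,\ -g_{11}Sp-g_{21}Tp,\ -g_{12}Sp-g_{22}Tp\bigr).\tag{2.2}$$
Suppose that $\alpha(p)=0$ at some point, with $p\ne0$. Since $Sp$ and $Tp$ are independent, the last two components force $g=0$, and the first two force $\operatorname{rk}Y\le n-2$. This contradicts (H2).

It follows that $\iota^t\Omega=-(\Omega\iota)^t$ is surjective on every fibre, and hence so is $\beta$. Thus (2.1) is a monad, and $F=\ker\beta/\operatorname{Im}\alpha$ is locally free of rank $2n-2(n-1)=2$.

From $W\cong W^*(d)$ we get $c_1(W)=nd$, so $c_1(F)=d$.

To compute $c_2$, restrict to a general plane. By (H2) it misses $\Sigma$ and $\Gamma$. Let $D$ be the plane curve of degree $nd$ defined by $\det Y$, which may be non-reduced. Define sheaves $L$ and $M$ on the plane by
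$$0\to\mathcal O^n\xrightarrow{Y}\mathcal O(d)^n\to L\to0,\qquad 0\to\mathcal O(-e_1)\oplus\mathcal O(-e_2)\xrightarrow{g}\mathcal O^2\to M\to0 .$$
Both matrices have corank at most 1 on the plane, so $L$ and $M$ are line bundles on $D$.

Let $\pi\colon W\to\mathcal O(d)^{2n}$ be the projection onto the first two blocks. Its image is the image of $(J\otimes Y\mid g\otimes I)$. In particular $\pi$ is an isomorphism where $\det Y\neq0$, and on the plane we have an exact sequence
$$0\to W\xrightarrow{\pi}\mathcal O(d)^{2n}\to M\otimes L\to0 .$$
Degrees of line bundles on $D$ are additive, so $\chi(M\otimes L)=\chi(M)+\chi(L)-\chi(\mathcal O_D)$. By Riemann–Roch on the plane, the same relation holds for $\operatorname{ch}_2$:
$$\operatorname{ch}_2(M\otimes L)=-\frac{e_1^2+e_2^2}{2}+\frac{nd^2}{2}+\frac{(e_1+e_2)^2}{2}=\frac{nd^2}{2}+e_1e_2 .$$
Hence $\operatorname{ch}_2(W)=nd^2/2-e_1e_2$, and (2.1) gives $\operatorname{ch}_2(F)=d^2/2-e_1e_2$. This means that $c_2(F)=e_1e_2$. ∎

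The degrees of the two columns of $g$ may differ. When they are far apart, the bundle is unstable.

**Proposition 2.4.** *If $ne_1<d$, then $H^0(F(ne_1-d))\ne0$. In particular, $F$ is unstable if $ne_1<d/2$.*

*Proof.* Put $t=ne_1-d<0$. Let $q=(q_0,\dots,q_{n-1})$, where $q_j=(-g_{11})^j\,g_{21}^{\,n-1-j}$. Then $(0,0,q,0)$ is a section of $V(t)$. Its image under $\Omega$ is
$$w=(g_{11}q,\ g_{21}q,\ 0,\ -Y'q)\in H^0(W(t)).$$
This section is nonzero, since the first column of $g$ is not zero. The components of $\beta(w)$ are $g_{11}q_j+g_{21}q_{j+1}=0$. Finally $H^0(\mathcal O(t))=0$, so $w$ has nonzero image in $H^0(F(t))$. ∎

## 3. A line and a plane

We now produce Hankel pairs. Consider the disjoint line and plane
$$\ell=\{X_0=X_1=X_2=0\},\qquad \Pi=\{X_3=X_4=0\}.$$
Throughout this section, $Y$ is an $n\times n$ Hankel matrix of forms of degree $d$ in $X_0,X_1,X_2$ such that:

- (P1) $\operatorname{rk}Y\ge n-1$ whenever $(X_0,X_1,X_2)\ne0$;
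- (P2) $\det Y=P^k$, where $k\ge2$ and $P$ is a nonzero form of degree $km$ for some integer $m\geq1$.

Thus $nd=k^2m$. Choose positive integers $a\le b$ with $a+b=k$, and put
$$u=X_3^{\,bm},\qquad v=X_4^{\,am}.$$
Then $uv$ has the same degree as $P$, and
$$P^k+(uv)^k=\prod_{\zeta^k=-1}(P-\zeta uv).$$
Let $A$ be the product of any $a$ of these factors, and let $B$ be the product of the other $b$. Set
$$g=\begin{pmatrix}A&u^k\\ v^k&B\end{pmatrix}.\tag{3.1}$$

**Proposition 3.1.** *$(Y,g)$ is a Hankel pair with $e_1=akm$ and $e_2=bkm$. The bundle $F=F(Y,g)$ has $c_1=d$ and $c_2=abk^2m^2$.*

*Proof.* Both $A$ and $v^k$ have degree $akm$, and both $u^k$ and $B$ have degree $bkm$. We have $\det g=AB-(uv)^k=P^k$, which is (H1). By (P1), $\Sigma=\ell$. The set $\Gamma$ is the curve $\{P=0\}$ in $\Pi$. This gives (H2), and the Chern classes follow from Theorem 2.3. ∎

The restriction to $\ell$ shows that $F$ does not split.

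**Proposition 3.2.** *Put $s=nabm$. Then*
$$F|_\ell\cong\mathcal O_\ell(s)\oplus\mathcal O_\ell(d-s),$$
*and $F$ is indecomposable.*

*Proof.* On $\ell$ we have $Y=Y'=0$ and $P=0$. So $A=c(uv)^a$ and $B=c^{-1}(uv)^b$ for a nonzero constant $c$, and
$$g|_\ell=\begin{pmatrix}cu^a\\ v^b\end{pmatrix}\begin{pmatrix}v^a&c^{-1}u^b\end{pmatrix}.$$
Neither factor vanishes at any point of $\ell$, and both entries of the column have degree $abm$. Therefore
$$W|_\ell=\operatorname{Im}(g\otimes I)\oplus\operatorname{Im}(g^t\otimes I)\cong\mathcal O_\ell(d-abm)^n\oplus\mathcal O_\ell(abm)^n .$$
By (2.2), $\alpha$ maps into the second summand. The quotient of that summand by $\operatorname{Im}\alpha$ is a line bundle of degree $nabm=s$. The map $\beta$ vanishes on the second summand, so it maps the first onto $\mathcal O_\ell(d)^{n-1}$. The kernel is a line bundle of degree $d-s$. This gives the splitting type.

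If $F$ were a sum of two line bundles, their degrees would be $s$ and $d-s$, and we would have $c_2=s(d-s)$. But $nd=k^2m$ gives $c_2=abk^2m^2=sd$, and $s\ne0$. ∎

The restriction to $\Pi$ gives a criterion for stability.

**Proposition 3.3.** *The bundle $F$ is stable if $k<2na$, and unstable if $k>2n^2a$.*

*Proof.* We have $e_1=and/k$, so the second statement follows from Proposition 2.4.

For the first, we work on $\Pi$. Let $\pi\colon W\to\mathcal O(d)^{2n}$ be as in the proof of Theorem 2.3. Then $\beta=\gamma\pi$, where
$$\gamma=(S^t\mid T^t)\colon\mathcal O(d)^{2n}\to\mathcal O(d)^{n-1}$$
is a constant surjection with kernel $\mathcal O(d)^{n+1}$. By (P1), the map $\pi\alpha\colon p\mapsto(YTp,-YSp)$ is injective on every fibre over $\Pi$. So we obtain a rank 2 bundle $C$ on $\Pi$ from the sequence
$$0\to\mathcal O_\Pi^{\,n-1}\xrightarrow{\pi\alpha}\mathcal O_\Pi(d)^{n+1}\to C\to0 .\tag{3.2}$$
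The map $\pi$ induces a map $F|_\Pi\to C$. It is injective, because it is an isomorphism where $P\ne0$.

We claim that this map vanishes on the subscheme $Z\subset\Pi$ defined by $P^a$. On $\Pi$ we have $g=\operatorname{diag}(P^a,P^b)$, so both $g$ and $\det Y$ vanish on $Z$. Together with (P1), this shows that the image of $Y|_Z$ is a subbundle of rank $n-1$. Hence
$$W_1=\pi(W|_Z)=\operatorname{Im}(J\otimes Y|_Z)$$
is a subbundle of $\mathcal O_Z(d)^{2n}$ of rank $2n-2$. Since $\beta$ is surjective, the kernel of $\gamma$ on $W_1$ is a subbundle of rank $n-1$. It contains the subbundle $\pi\alpha(\mathcal O_Z^{n-1})$, which has the same rank, so the two are equal. This proves the claim.

As $\deg P^a=e_1$, we get an inclusion
$$F|_\Pi\subset C(-e_1).\tag{3.3}$$
By (3.2), $H^0(C(-t))=0$ for $t>d$. If $k<2na$, then $e_1>d/2$, and so $H^0(F|_\Pi(-j))=0$ for all $j\ge d/2$.

Now suppose that $F(-j)$ has a nonzero section for some $j\ge d/2$. Let $r\geq0$ be its order of vanishing along $\Pi$. The sheaf $\mathcal I_\Pi^r/\mathcal I_\Pi^{r+1}$ is a sum of copies of $\mathcal O_\Pi(-r)$. So the leading term of the section gives a nonzero section of $F|_\Pi(-j-r)$, which is impossible. ∎

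**Remark 3.4.** If $a=b$, both sides of (3.3) have $c_1=d$, so they are equal. In that case $F|_\Pi$ has the minimal free resolution
$$0\to\mathcal O_\Pi(-e_1)^{n-1}\to\mathcal O_\Pi(d-e_1)^{n+1}\to F|_\Pi\to0 .$$

## 4. The $F_{a,b}$ bundles

It remains to exhibit matrices satisfying (P1) and (P2). Given $a\le b$ and $k=a+b$, put $x=X_0^k$, $y=X_1^k$, $z=X_2^k$, and
$$Y=\begin{pmatrix}-x^k&\tfrac12(y^k-z^k)&0\\[2pt] \tfrac12(y^k-z^k)&0&\tfrac12(y^k+z^k)\\[2pt] 0&\tfrac12(y^k+z^k)&x^k\end{pmatrix}.\tag{4.1}$$
This is a Hankel matrix with $n=3$ and $d=k^2$. Its principal $2\times2$ minors are
$$-\tfrac14(y^k-z^k)^2,\qquad -\tfrac14(y^k+z^k)^2,\qquad -x^{2k}.$$
They vanish together only when $x=y=z=0$, so (P1) holds. Moreover
$$\det Y=\tfrac14x^k\bigl((y^k+z^k)^2-(y^k-z^k)^2\bigr)=(xyz)^k ,$$
so (P2) holds with $P=xyz$ and $m=3$.

**Definition 4.1.** We let $F_{a,b}=F(Y,g)$, with $Y$ as in (4.1) and $g$ as in (3.1).

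*Proof of the Main Theorem.* By Propositions 3.1 and 3.2, $F_{a,b}$ is an indecomposable rank 2 bundle with $c_1=k^2$ and $c_2=9abk^2$. Its discriminant is
$$\Delta(F_{a,b})=k^2(36ab-k^2)=k^2\bigl(8k^2-9(b-a)^2\bigr).\tag{4.2}$$

(1) By Proposition 3.3, the bundle is stable if $k<6a$, that is, if $b<5a$. The bundle $F_{1,1}$ has Chern classes $(4,36)$, so $F_{1,1}(-2)$ has Chern classes $(0,32)$.

(2) By the same proposition, the bundle is unstable if $k>18a$, that is, if $b>17a$. We have $k^2-36ab=a^2+b(b-34a)$, which is positive for $b\ge34a$. For $(a,b)=(1,34)$ we find $c_1=1225=595+630$ and $c_2=374850=595\cdot630$.

For the last two statements, note that $\Delta$ is unchanged by twists and deformations. Pulling back along a finite map given by forms of degree $r$ multiplies it by $r^2$. So when $\Delta\neq0$, all these operations preserve its class in $\mathbb Q^*/\mathbb Q^{*2}$.

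(3) We have $\Delta(F_{HM})=15$, which has odd 3-adic valuation. On the other hand, $8i^2-j^2\equiv-(i^2+j^2)\not\equiv0\pmod 3$ unless $3$ divides both $i$ and $j$. Hence every nonzero integer of the form $8i^2-j^2$ has even 3-adic valuation. By (4.2), so does $\Delta(F_{a,b})$.

(4) Take $b=a+1$. Then $F_{a,b}$ is stable, $k$ is an arbitrary odd number $\ge3$, and $\Delta(F_{a,b})$ has the class of $8k^2-9$.

Let $p\equiv1\pmod 8$ be a prime. Since 2 is a square modulo $p$, there is an odd $k\ge3$ with $p\mid 8k^2-9$. Such a $k$ is prime to $p$. After replacing $k$ by $k+2p$ if necessary, $p$ divides $8k^2-9$ exactly once.

There are infinitely many such primes, while a given class has odd valuation at only finitely many primes. So these stable bundles represent infinitely many classes in $\mathbb Q^*/\mathbb Q^{*2}$. ∎

We close by showing that the Horrocks–Mumford bundle comes from the same construction.

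**Proposition 4.2.** *The Hankel matrix*
$$Y=\begin{pmatrix}X_0&X_1&0&X_2\\ X_1&0&X_2&0\\ 0&X_2&0&X_0\\ X_2&0&X_0&-4X_1\end{pmatrix}$$
*satisfies (P1) and (P2) with $k=2$ and $m=1$. The resulting bundle is $F_{HM}(1)$, up to an automorphism of $\mathbb P^4$.*

*Proof.* Expanding gives $\det Y=(X_2^2+X_0X_1)^2$, which is (P2). Two of the principal $3\times3$ minors are $-X_0^3$ and $4X_1^3$, and $Y$ is invertible at $(0,0,1)$. So (P1) holds.

Here $n=4$, $d=1$ and $a=b=1$. By Propositions 3.1 and 3.3, the bundle $F$ is stable with $c_1=1$ and $c_2=4$. Then $F(-1)$ is stable with $c_1=-1$ and $c_2=4$, and the uniqueness theorem of [DS] applies. ∎

**Remark 4.3.** For this matrix, Proposition 3.2 gives $F_{HM}|_\ell\cong\mathcal O_\ell(3)\oplus\mathcal O_\ell(-4)$. So $\ell$ is one of the 25 jumping lines of order 3 described in [BHM]. Remark 3.4 gives
$$0\to\mathcal O_\Pi(-3)^3\to\mathcal O_\Pi(-2)^5\to F_{HM}|_\Pi\to0,$$
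which is the generic resolution $(3,3,3)(2,2,2,2,2)$ in the list of [Bo].
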